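\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\BC}{\operatorname{BC}}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}

\title[Hadamard orders congruent to 4 modulo 8]
{S-matrices and the density of Hadamard orders congruent to 4 modulo 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The S-matrix inequality is attained in order $n$ exactly when a Hadamard
matrix of order $n+1$ exists, and the Hadamard conjecture reduces to the orders
congruent to $4$ modulo $8$. We prove that, for every fixed $j$ and all large
$x$, at least $x/\log^{(j)}x$ of these orders up to $x$ are Hadamard orders,
where $\log^{(j)}$ is the $j$-fold iterated logarithm. The best published
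bound is $x/(\log x)^{1-o(1)}$, even when all multiples of four are counted.
The proof turns the problem into a decomposition of a complete graph into
supports of skew weighing matrices. Most of the pieces come from complementary
sequences. An exceptional piece, built from two Paley matrices and two Golay
pairs, supplies the residue $4$ modulo $8$, and a Romanoff-type argument counts
the resulting orders.
\end{abstract}
\maketitle

\section{Introduction and main theorem}

Let $\|A\|_F$ be the Frobenius norm of a real matrix $A$. A \emph{Hadamard
matrix} of order $n$ has entries $\pm1$ and satisfies $HH^T=nI$. Normalizing a
Hadamard matrix of order $n+1$ and deleting its first row and column gives an
\emph{$S$-matrix} of order $n$, that is, a zero-one matrix with
$S^TS=\frac{n+1}4(I+\mathbf 1\mathbf 1^T)$. Every $S$-matrix arises in this way.

In their study of optical masks, Sloane and Harwit [17] sought the minimum of
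$\|A^{-1}\|_F$ over $n\times n$ matrices with entries in $[0,1]$. They predicted
that
\[
\|A^{-1}\|_F\ge\frac{2n}{n+1},
\tag{1.1}
\]
with equality only for $S$-matrices. This was proved by Cheng [3] for odd $n$,
by Frankel and Urschel [8] for $n\ge1000$, and in the remaining cases by
Zhang [23] and Li [12]. Thus (1.1) answers the original question precisely when
$n+1$ is a Hadamard order. The Hadamard conjecture asserts that every multiple
of $4$ is such an order.

Paley's matrices [14] give $\gg x/\log x$ Hadamard orders up to $x$. Using
their products, de Launey and Gordon [5] raised this to
\[
\frac{x}{\log x}\exp\bigl((0.8178\ldots+o(1))(\log\log\log x)^2\bigr),
\]
and showed that the other main constructions do not improve the bound. It is
still the bound recorded in the recent survey [7]. The theorems of Seberry [16]
and Craigen [4] reach every odd part $m$, but only in orders $2^tm$ with $t$
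growing with $m$. Young [22] has constructed $n-O(n^{3/4})$ orthogonal sign
vectors of every length $n$ divisible by $4$.

Since Hadamard orders can be doubled, the conjecture is equivalent to its case
$n\equiv4\pmod8$. This case is out of reach of Kronecker products and of the
theorems on orders $2^tm$. We show that it holds with a density that decays
more slowly than the reciprocal of any iterated logarithm.

\textbf{Theorem 1.1.} Fix $j\ge1$. For all sufficiently large $x$,
\[
\boxed{\#\{n\le x:\ n\equiv4\ (\mathrm{mod}\ 8),\ n\text{ is a Hadamard order}\}
\ \ge\ \frac{x}{\log^{(j)}x}.}
\]
Consequently, (1.1) is attained in at least $x/\log^{(j)}x$ orders $n\le x$
with $n\equiv3\pmod 8$.

The theorem stops short of positive density. The whole loss comes from the
slowly growing size of the complementary sets in Lemma 3.1. A bounded size
there would give positive lower density by the same proof.

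The matrices have order $T(Tw+1)$, where $T\equiv4\pmod8$ grows very slowly
with $x$. The argument has three parts.

\begin{enumerate}
\item A pair of unbiased Hadamard matrices of order $T$ reduces the problem to
decomposing the complete graph on $Tw+1$ vertices into supports of skew
weighing matrices of weight $w$ (Section 2).
\item Complementary sequences decompose a large class of Cayley graphs
(Sections 3 and 4). The weighing matrices obtained have order divisible by $8$,
so they cannot suffice. Section 5 constructs one of order $4$ modulo $8$, whose
weight is a scaled product of two primes plus a power of $4$.
\item The exceptional matrix lives on a cyclic group whose order is unrelated
to $Tw+1$. In Section 6 we fit it into the complete graph by cutting three long
cyclic diagonals into nine short ones. Section 7 counts the admissible weights.
\end{enumerate}

Several ingredients have classical models. Rank-one blocks were used by
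Kharaghani [11], and an identity matrix plus a skew weighing matrix appears in
Miyamoto's construction [13]. The combination of complementary sequences with
anticommuting signed permutation matrices is Craigen's method [4]; see also
[22]. The product rule (3.2) is Turyn's multiplication of Golay pairs [20]. The
functions in Lemma 2.1 are modelled on the difference sets of Xia [21] and
Chen [2], and unbiased pairs of order $36$ are due to Best and Kharaghani [1].

Throughout, $[a]=\{0,1,\ldots,a-1\}$.

\section{Reduction to a graph decomposition}

\subsection{A pair of unbiased Hadamard matrices}

\textbf{Lemma 2.1.} Let $q\equiv1\pmod4$ be a prime power and $T=4q^4$. There
are Hadamard matrices $R_1,R_2$ of order $T$ such that $R_1R_2/\sqrt T$ has
entries $\pm1$.

\textbf{Proof.} Put $n=q^2$ and $\F=\F_n$. Let $\eta$ be the quadratic
character of $\F$, which is trivial on $\F_q^*$, and let $\psi$ be the canonical
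additive character. By the Davenport--Hasse theorem, the Gauss sum of $\eta$ is
$-q$. Index the points of the projective line by $u_t=(1,t)$ for $t\in\F$ and
$u_\infty=(0,1)$, and let $C$ be the symmetric matrix
$C_{tt'}=\eta(\det(u_t,u_{t'}))$. Write $\Omega_\pm=\{t\in\F^*:\eta(t)=\pm1\}$.

We first find four eigenvectors of $C$. For $\omega\in\F^*$, the sum
$\sum_{s\in\F_q}\eta(t-\omega s)$ equals $(q-1)\eta(\omega)$ if
$t\in\omega\F_q$, and $-\eta(\omega)$ otherwise. Hence
$1_{\omega\F_q}+\eta(\omega)1_{\{\infty\}}$ has eigenvalue $\eta(\omega)q$. Each
of $\Omega_\pm$ is a union of $(q+1)/2$ punctured lines, an odd number. Adding
the corresponding eigenvectors with signs of sum $1$, we obtain $x_\pm$ with
\[
Cx_\pm=\pm qx_\pm,\qquad x_\pm(0)=1,\qquad x_\pm(\infty)=\pm1,
\]
such that $x_\pm$ takes values in $\{1,-1\}$ on $\Omega_\pm$ and vanishes on
$\Omega_\mp$.

Next let $\zeta\in\F^*$ have order $q+1$; it is a square. Choose $y_\pm$ with
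values in $\{1,-1\}$ on $\Omega_\pm$, zero elsewhere, and
$y_\pm(\zeta t)=-y_\pm(t)$. These functions are combinations of multiplicative
characters $\chi$ with $\chi^q=\chi\eta$. For such $\chi$, the Gauss sums of
$\chi$ and $\chi\eta$ agree, so the Jacobi sum $J(\chi,\eta)$ is $-q$ and
$C\chi=-q\chi\eta$. Thus $Cy_\pm=\mp qy_\pm$.

Put $\alpha=x_++y_-$, $\beta=x_-+y_+$, and $h=\alpha\beta$. All three have
values $\pm1$. We have $h(0)=1$ and $h(\infty)=-1$, and
$\sum_{\Omega_\pm}h=\langle x_\pm,y_\pm\rangle=0$. Define complex-valued
functions $a_r,b_r$ on the projective line by the following table.
\[
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{\text{on }\Omega_\sigma\ (\sigma=\pm1)}
&\multicolumn{2}{c}{\text{at }0\text{ and }\infty}\\
r&2a_r&2b_r&2a_r&2b_r\\ \hline
1&\sigma(1+h\qi)&\alpha+\beta\qi&-(1+h\qi)&1+h\qi\\
2&\sigma-h\qi&\alpha-\sigma\beta\qi&1+h\qi&1+h\qi\\
3&\sigma(1-h\qi)&\sigma(\alpha+\beta\qi)&-(1+h\qi)&1-h\qi
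\end{array}
\]
Direct multiplication gives
\[
a_3=a_1a_2-b_1\bar b_2,\qquad b_3=a_1b_2+b_1\bar a_2.
\tag{2.1}
\]
The sums $\sum_ta_r(t)$ are $-1,1,-1$ for $r=1,2,3$. Moreover,
\[
2b_2=(x_++y_-)+(x_--y_+)\qi,\qquad 2b_3=(x_+-y_-)+(y_+-x_-)\qi,
\]
so $Cb_r=q\bar b_r$ for all three values of $r$.

Define even quaternion-valued functions on $\F^2$ by
\[
f_r(0)=\sum_ta_r(t),\qquad
f_r(\lambda u_t)=a_r(t)+\eta(\lambda)b_r(t)\qj\quad(\lambda\in\F^*).
\]
Then $|f_r|=1$, and $f_1f_2=f_3$ by (2.1). Let $\Phi_r$ be the Fourier
transform $v\mapsto n^{-1}\sum_uf_r(u)\psi(\det(u,v))$, taken in each of the
four real coordinates. It follows that
\[
\Phi_1*\Phi_2=n\Phi_3,\qquad \Phi_r*\bar\Phi_r=n^2\,1_{\{0\}}.
\tag{2.2}
\]
Summing first over $\lambda$ shows that the transform keeps $f_r(0)$ and $a_r$,
and replaces $b_r$ by $-Cb_r/q=-\bar b_r$:
\[
\Phi_r(0)=\pm1,\qquad
\Phi_r(\lambda u_t)=a_r(t)-\eta(\lambda)\bar b_r(t)\qj .
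\]

The group of $24$ Hurwitz units maps onto $\Z_3$ with the quaternion group as
kernel. A unit with all coordinates $\pm\frac12$ has class $1$ if the product
of its coordinates is positive, and class $-1$ otherwise. By the table,
$\Phi_1$ and $\Phi_2$ take values of class $0$ or $-1$, and $\Phi_3$ takes
values of class $0$ or $1$. Fix a unit $\varpi$ of class $-1$. Then
$\varpi\Phi_1$, $\Phi_2\varpi$ and $\varpi\Phi_3\varpi$ never have class $0$, so
all their coordinates are $\pm\frac12$. Form the three matrices with $(u,v)$
entries
\[
2\varpi\Phi_1(u-v),\qquad 2\Phi_2(u-v)\varpi,\qquad 2\varpi\Phi_3(u-v)\varpi,
\]
and replace each quaternion by its real $4\times4$ matrix of left
multiplication. This gives sign matrices $R_1,R_2,R_3$ of order $4n^2=T$. By
(2.2) they are Hadamard matrices and $R_1R_2=2nR_3$. $\square$

\subsection{Good graphs}

A \emph{weighing matrix of weight $w$} is a square matrix $W$ with entries
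$0,\pm1$ and $WW^T=wI$. If $W^T=-W$, its support is a $w$-regular graph. Fix
$w$, and call a graph \emph{good} if it is the image of such a support under a
map of vertices that is bijective on edges. The map may identify vertices.

An edge-disjoint union of good graphs is good, by taking direct sums. So is the
image of a good graph under a map that is bijective on edges. The bipartite
support of any weighing matrix $X$ of weight $w$ is good, because it is the
support of $\left(\begin{smallmatrix}0&X\\-X^T&0\end{smallmatrix}\right)$.

\textbf{Lemma 2.2.} Let $T$ be as in Lemma 2.1 and $N=Tw+1$. If the complete
graph $K_N$ is good, then there is a Hadamard matrix of order $TN$.

\textbf{Proof.} Let $W$ be the skew weighing matrix. Every vertex of $K_N$ has
exactly $(N-1)/w=T$ preimages. Thus $W$ is an $N\times N$ array of $T\times T$
blocks, with zero diagonal blocks and exactly one nonzero entry in every other
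block. Put
\[
H=(I_N\otimes R_1)\,(W+T^{-1/2}I)\,(I_N\otimes R_2).
\]
The diagonal blocks of $H$ equal $R_1R_2/\sqrt T$. Every other block is, up to
sign, a column of $R_1$ times a row of $R_2$. Hence $H$ is a sign matrix. Since
$W$ is skew, $HH^T=T^2(w+T^{-1})I=TN\,I$. $\square$

\section{Complementary sets in every length}

From now on $x$ is large. We call a quantity \emph{small} if, for each fixed
$j$, it is at most $\log^{(j)}x$ once $x$ is large enough. Sums, products and
exponentials of small quantities are small. A \emph{sign polynomial of length
$\ell$} has the form $\sum_{i\in[\ell]}\pm z^i$. For a matrix of polynomials,
$U^*(z)=U(z^{-1})^T$.

\textbf{Lemma 3.1.} There is a small power of two $\kappa$ such that, for every
positive integer $\ell\le x$, there are sign polynomials $f_1,\ldots,f_\kappa$
of length $\ell$ with $\sum_if_if_i^*=\kappa\ell$.

We use a theorem of Drappeau and Shao [6]: there are absolute constants $s$ and
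$C_1$ such that every sufficiently large integer $u$ is a sum of $s$ squares of
integers with no prime factor above $(\log u)^{C_1}$.

\textbf{Proof.} For powers of two $d$ and $e$, let $\cL(d,e)$ be the set of
$\ell\ge1$ for which there is a $d\times d$ block matrix $U(z)$ with
$UU^*=d\ell I$, each block having the form $\sum_{i\in[\ell]}P_iz^i$ with signed
permutation matrices $P_i$ of order $e$. Multiply every block by a Hadamard
matrix of order $e$. Any row of the result consists of $de$ polynomials of the
required kind. So it suffices to put all $\ell\le x$ in one $\cL(d,e)$ with $de$
small.

We have three rules:
\begin{gather}
1\in\cL(1,1),\qquad \cL(d,e)\subseteq\cL(2d,e)\cap\cL(d,2e),\tag{3.1}\\
a,b\in\cL(d,e)\ \Longrightarrow\ dab\in\cL(d,e),\tag{3.2}\\
a,b\in\cL(d,e)\ \Longrightarrow\ a+b\in\cL(2d,de^2).\tag{3.3}
\end{gather}
Kronecker products give (3.1). Let $U,V$ be matrices for $a,b$. For (3.2) take
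$U(z)\Delta(z)V(z^{da})$, where $\Delta$ has diagonal blocks $z^{ca}I$,
$c\in[d]$. For (3.3), index the blocks by $\Z_d$, and group the rows and columns
of $A=U\otimes I$ and $A'=I\otimes V$ by the sum of their two block indices.
Both matrices then have the required form with blocks of order $de^2$, and they
commute. With $P=A+z^aA'$ and $Q=A-z^aA'$, take
\[
\begin{pmatrix}P&Q\\-z^{a+b-1}Q^*&z^{a+b-1}P^*\end{pmatrix}.
\]
By (3.1) and (3.3), all sums of at most $2^t$ members of $\cL(d,e)$ lie in one
set $\cL(2^td,e')$ with $2^tde'\le(2de)^{2^t}$.

\emph{Claim.} There is an absolute constant $C$ with the following property.
Suppose that $d\ge2$, $y'\ge16$, $y\ge d^{C\log\log y'}$, and $\cL(d,e)$
contains all positive integers up to $y$. Then some $\cL(d',e')$ with $d'\le Cd$
and $d'e'\le(de)^C$ contains all positive integers up to $y'$.

If $C$ is large, every $u\le y'$ is a sum of at most $s$ integers with no prime
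factor above $y$. Such an integer is a product of factors at most $y$, all but
one of which exceed $\sqrt y\ge d^8$. If it is at most $d^{8a}$, then $a+1$
factors suffice, and we may pad with ones. By (3.2),
\[
d^au\text{ is a sum of at most $s$ members of }\cL(d,e)
\qquad(0\le u\le\min(y',d^{8a})).
\tag{3.4}
\]
Fix an absolute constant $t$ with $2^t\ge s+2$, and put $d_1=2^td\le d^{t+1}$.
All the corresponding numbers $1+d^au$ lie in one set $\cL(d_1,e_1)$.

Let $y<\ell\le y'$, and let $J$ be maximal with $d^{2^{J+2}}\le\ell$. Then
$J\le2\log\log y'$, and $J$ is large because $\ell>d^C$. Write
\[
\ell=r+d_1^{J-1}m,\qquad m\equiv1\pmod d,\qquad 0\le r<d\,d_1^{J-1}.
\]
Since $d\,d_1^{J-1}\le d^{(t+1)J}$, we have $r\le y$ and $m\ge d^{2^{J+1}}$.
Choose $u_i\in[d^{2^i}]$ successively so that
\[
\Pi=\prod_{i\in[J]}(1+d^{2^i}u_i)\equiv m\pmod{d^{2^J}}.
\]
Then $\Pi<d^{2^{J+1}}\le m$, and $d_1^{J-1}\Pi\in\cL(d_1,e_1)$ by (3.2). Thus
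\[
\ell=r+d_1^{J-1}\Pi+d^{2^J}u,\qquad 0\le u\le\ell<d^{8\cdot2^J}.
\]
By (3.4), $\ell$ is a sum of at most $s+2$ members of $\cL(d_1,e_1)$. This
proves the claim.

All powers of two lie in $\cL(2,1)$. Binary expansion therefore puts all
positive integers up to a large absolute constant $y_0$ in some $\cL(d_0,e_0)$
with $2\le d_0\le10\log y_0$. Apply the claim repeatedly with
$y_{i+1}=\exp\exp\sqrt{\log y_i}$. Its hypothesis reads
$C\log d_i\le\sqrt{\log y_i}$, and this holds because $d_i\le C^id_0$. We have
$y_{i+2}\ge\exp y_i$, whereas $\log(d_ie_i)$ grows at most exponentially in
$i$. So $d_ie_i$ is small for the first $i$ with $y_i\ge x$. $\square$

\section{Good Cayley graphs}

All groups in this section are abelian and have order at most $x$. A \emph{box}
of rank $r\le4$ is a set
\[
b+[\ell_1]z_1+\cdots+[\ell_r]z_r
\]
in which all the sums are distinct. We say that it has a \emph{side} of length
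$\ell_i$ in the direction $z_i$. A set is \emph{simple} if it is a disjoint
union of at most $c_0$ boxes. Here $c_0$ is a sufficiently large absolute
constant; the numbers of boxes that occur in Section 6 do not depend on it.

For $S\subseteq\Gamma$, let $\BC(\Gamma,S)$ be the bipartite graph on two copies
of $\Gamma$ in which $u$ on the left is joined to $v$ on the right when
$v-u\in S$. For an automorphism $\theta$ with $\theta^2=1$, let $E_\theta(S)$ be
the graph on $\Gamma$ with edges $\{u,\theta u+s\}$, where $u\in\Gamma$ and
$s\in S$. We use it only when these are distinct two-element sets, and we write
$E(S)$ when $\theta=1$.

\textbf{Lemma 4.1.} There is a small power of two $k\ge c_0$ with the following
property. Suppose that $2k\mid w$, that $P\subseteq\Gamma$ is simple and
disjoint from $c-P$, and that $w$ divides $2k|P|$. Replace every vertex of
$\BC(\Gamma,P\cup(c-P))$ by $k$ vertices and every edge by $K_{k,k}$. The
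resulting graph is good.

\textbf{Proof.} Order $P$ box by box, and each box lexicographically. Cut this
list into segments of size $w/(2k)$. Each segment is a union of at most $c_1$
boxes, where $c_1\ge c_0+16$ is a fixed power of two. We may therefore assume
that $2k|P|=w$ and that $P$ has at most $c_1$ boxes.

Work in the group ring $\Z[\Gamma]$, with $*$ induced by inversion. Products of
the polynomials in Lemma 3.1 give, for each box $P'$, a list of $\kappa^4$
elements with coefficients $\pm1$ on $P'$ and $\sum ff^*=\kappa^4|P'|$. Add the
lists for the different boxes term by term, with signs given by the rows of a
Hadamard matrix of order $c_1$. We obtain $\nu=c_1\kappa^4$ elements $f_i$ with
coefficients $\pm1$ on $P$ and $\sum f_if_i^*=\nu|P|$. Put
\[
g_i=f_i+cf_i^*,\qquad g_{\nu+i}=f_i-cf_i^*.
\]
These have coefficients $\pm1$ on $P\cup(c-P)$. They satisfy
$\sum g_ig_i^*=4\nu|P|$ and $g_i^*=\epsilon_ic^{-1}g_i$, where $\epsilon_i=1$ in
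the first half of the list and $\epsilon_i=-1$ in the second.

The usual tensor construction of Clifford generators gives $2\nu$ anticommuting
signed permutation matrices $A_i$ of order $2^\nu$ with $A_i^T=\epsilon_iA_i$.
Let $\Pi_i$ be the permutation matrices of the regular representation of an
elementary abelian group of order $2\nu$. Then
$X_0=\sum_ig_i\,\Pi_i\otimes A_i$ satisfies
\[
X_0X_0^*=c^{-1}X_0^2=\sum_ig_ig_i^*\,I.
\]
Multiply each block of $X_0$ by a Hadamard matrix of order $2^\nu$. The result
$X$ has order $k=2^{\nu+1}\nu$, all its entries are of the form $\pm g_i$, and
$XX^*=2k|P|I=wI$. In the regular representation of $\Gamma$, it is a weighing
matrix with the required bipartite support. $\square$

Fix this $k$, assume that $2k\mid w$, and put
\[
F=2k^2.
\]

\textbf{Lemma 4.2.} Let $P$ be simple, and suppose that the sums defining $S$
below are distinct.
\begin{enumerate}
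\item[(i)] If $S=P+[k^2]z$ is disjoint from $c-S$ and $kw$ divides $2|S|$, then
$\BC(\Gamma,S\cup(c-S))$ is good.
\item[(ii)] If $S=P+[F]z$ is disjoint from $-S$ and $kw$ divides $|S|$, then
$E(S)$ is good.
\item[(iii)] If $S=P+H$ is disjoint from $c-S$, where $H$ is a subgroup of order
$k$, and $w$ divides $2|S|$, then $\BC(\Gamma,S\cup(c-S))$ is good.
\end{enumerate}

\textbf{Proof.} For (i), apply Lemma 4.1 with $c-(k^2-1)z$ in place of $c$. Map
the left vertex $(u,a)\in\Gamma\times[k]$ to $u-az$, and the right vertex
$(v,b)$ to $v+kbz$. This is bijective on edges, since $a+kb$ runs once through
$[k^2]$. For (ii), apply (i) to $P+[k^2]z$ with $c=-k^2z$, and identify the two
copies of $\Gamma$. Part (iii) is Lemma 4.1 in $\Gamma/H$. $\square$

The next lemma absorbs two twisted boxes at the cost of using two untwisted
ones.

\textbf{Lemma 4.3.} Let $\Gamma$ have odd order at most $x/2$. Let $P$ and
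$Q=-Q$ be boxes, each with a side of length divisible by $F$ in the same
direction $z$; we allow $Q$ to be empty. Suppose that $kw$ divides $|P|+|Q|$.
Then, for any $p,d\in\Gamma$, the graph
\[
E_\theta(P)\ \cup\ E_\theta(P+p)\ \cup\ E(d+\theta Q)\ \cup\ E(\theta d+p+Q)
\]
is good, provided that its four parts are edge-disjoint.

\textbf{Proof.} Since $|\Gamma|$ is odd, $P=p_1+P^\circ$ with
$P^\circ=-P^\circ$. Halving $P^\circ$ and $Q$ along the direction $z$ and using
Lemma 4.2(i) with $c=0$, we see that
\[
\BC\bigl(\Gamma\times\Z_2,\ (P^\circ\times\{0\})\cup(Q\times\{1\})\bigr)
\]
is good. Map its vertices to $\Gamma$ by
\begin{align*}
\text{left:}\quad&(u,0)\mapsto\theta u,&(u,1)&\mapsto u+p_1+p+\theta d,\\
\text{right:}\quad&(v,0)\mapsto v+p_1,&(v,1)&\mapsto\theta v+d.
\end{align*}
The edges of types $00$, $11$, $01$ and $10$ map bijectively onto the four
stated graphs, in that order. $\square$

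\section{The exceptional weighing matrix}

Let $q_1,q_2\equiv1\pmod4$ be primes and put $L_i=(q_i+1)/2$. Let $L_3>2F^2$ be
odd, and assume that $L_1,L_2,L_3$ are pairwise coprime. Let $G_i$ be cyclic of
order $L_i$, so that $G=G_1\times G_2\times G_3$ is cyclic. Finally, let $g$ be
a power of two, and set
\[
w=4F^2q_1q_2+4g^2,\qquad\text{where }\ 2F^2\le g\le\tfrac12\min(L_1,L_2).
\tag{5.1}
\]

\textbf{Lemma 5.1.} There is a skew weighing matrix $W$ of weight $w$, indexed
by $36$ copies of $G$, whose support has no edge inside a copy. The edges from
one copy to another, if there are any, are the pairs $(u,\theta u+p)$ with
$u\in G$ and $p\in P$. Here $\theta$ is an automorphism with $\theta^2=1$ and
$P$ is a box of rank at most $3$, both depending on the two copies, and:
\begin{enumerate}
\item[(a)] $P$ has a side of length divisible by $2F^2$ in a direction that
generates $G_3$ or $G_1\times G_2$;
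\item[(b)] $G\setminus P$ is a disjoint union of at most four boxes of rank at
most $3$.
\end{enumerate}

\textbf{Proof.} Let $\tau$ generate a cyclic group of order $9$, and regard
elements of $\Z[G\times\langle\tau\rangle]$ as matrices through the regular
representation. Let $R$ be the permutation matrix of inversion. Let $\rho$ be
that of the automorphism which inverts $G_2$ and fixes the other factors, and
write $f'=\rho f\rho$. Put
\[
\iota=\begin{pmatrix}0&R\\-R&0\end{pmatrix},\qquad
[f,h]=\begin{pmatrix}f&h\\-h^*&f^*\end{pmatrix}.
\]
We let $\rho$ and the group ring act diagonally on the two blocks. Then
\[
\iota^T=-\iota,\qquad\iota^2=-I,\qquad\iota f=f^*\iota,\qquad\iota\rho=\rho\iota.
\]
The matrix $[f,h]$ commutes with $\iota$ and with the group ring, and
$[f,h][f,h]^T=(ff^*+hh^*)I$.

We use the two-circulant form of Paley's conference matrix [9,19]. It gives
$a_i,b_i\in\Z[G_i]$ with $a_i^*=a_i$, $b_i^*=b_i$ and $a_i^2+b_i^2=q_i$, whose
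coefficients are all $\pm1$, except that $a_i$ vanishes at the identity. Recall
also that Golay pairs, that is, pairs of sign polynomials of length $\ell$ with
$ff^*+hh^*=2\ell$, exist whenever $\ell$ is a power of two.

Let $a_3,b_3$ be a Golay pair of length $2F^2$ in a generator of $G_3$, and put
\[
X=[a_1,b_1]\,[\tau,0]\,[a_2,b_2]\,[\tau^2,0]\,[a_3,b_3].
\]
Then $XX^T=4F^2q_1q_2I$, and $X$ commutes with $\iota$, $\rho$ and the group
ring. Each of its four blocks is a sum of four terms carrying the distinct
powers $\tau^{\pm1\pm2}$. Each term has coefficients $\pm1$ on a box
$P_1\times P_2\times P_3$, where $P_i$ is $G_i$ or $G_i\setminus\{0\}$ for
$i=1,2$, and $P_3$ is an interval of length $2F^2$. Such a box satisfies (a)
and (b).

Next let $z$ generate $G_1\times G_2$, and let $f,h$ be a Golay pair of length
$g$ in $z$. The matrix $Y=f+\tau h\iota$ satisfies $YY^T=2gI$. Hence
\[
S=Y\iota\rho Y^T=(ff'+\tau^2hh')\,\iota\rho+(\tau^{-1}fh'^*-\tau hf'^*)\,\rho
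\tag{5.2}
\]
is skew, satisfies $SS^T=4g^2I$, and commutes with $X$. In additive notation,
write $z=z_1+z_2$ with $z_i\in G_i$, and $z'=z_1-z_2$. The sums in
$[g]z+[g]z'$ are distinct because $2g\le\min(L_1,L_2)$. So each of the four
products in (5.2) has coefficients $\pm1$ on a translate of this box, which
satisfies (a).

To check (b), arrange $G_1\times G_2$ as a cycle with step $z$. By the three-gap
theorem [18], the set $[g]$ splits into at most three intervals, on each of
which the distance from $jz'$ to the next point of $[g]z'$ is constant. The
complement of $[g]z+[g]z'$ in $G_1\times G_2$ is therefore a union of at most
three boxes. The rest of $G$ is one more box.

Finally, put
\[
W=\begin{pmatrix}S&X\\-X^T&-S\end{pmatrix}.
\]
This matrix is skew and $WW^T=wI$. It is indexed by $4\cdot9$ copies of $G$. The
powers of $\tau$ ensure that two copies are joined by at most one of the terms
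listed above, and that no copy is joined to itself. The automorphism $\theta$ is
$1$, $\rho$ or $-\rho$. Each $P$ is the image of one of the listed boxes under
$\pm1$ or $\pm\rho$, and these maps preserve (a) and (b). $\square$

\section{Decomposing the complete graph}

Let $B$ be a prime factor of $2^{F^2}+1$. Since $F^2$ is a power of two,
$B\equiv1\pmod{2F^2}$. The powers of $5$ represent every class congruent to $1$
modulo $4$ in $\Z_{2k}$. We can therefore choose a small power $q$ of $5$ with
$q\equiv-3\pmod{2k}$ such that
\[
T=4q^4\quad\text{satisfies}\quad T\equiv324\pmod{2k},\qquad T\ge1000kB.
\tag{6.1}
\]
Put $Z=20TF^2$. All of $F,B,T,Z$ are small.

\textbf{Proposition 6.1.} Let $q_1,q_2\equiv1\pmod4$ be primes such that $L_1$
and $L_2$ are coprime and have no prime factor up to $Z$. Let $w$ be as in
(5.1), and suppose that $N=Tw+1$ is divisible by $B$ and is at most $x/2$. Then
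$K_N$ is good.

The proof occupies the rest of this section. Note that
\[
4F^2\mid w,\qquad 4F^2L_1L_2\le w\le20F^2L_1L_2.
\]
Put $N_0=N/B$. Then $N_0\equiv1\pmod{2F^2}$ and $N_0\ge1000kw$. Choose $L_3$ so
that $\Lambda=L_1L_2L_3$ satisfies
\[
\Lambda\equiv N_0\pmod{2k},\qquad N_0/3-2kL_1L_2<\Lambda\le N_0/3,
\]
and put $\ell=(N_0-\Lambda)/2$. We obtain
\[
N_0=\Lambda+2\ell,\qquad k\mid\ell,\qquad0\le\ell-\Lambda\le w,\qquad
\Lambda\ge300kw.
\tag{6.2}
\]
Also $L_3$ is odd and $2F^2<L_3\le Z$, so $L_3$ is coprime to $L_1L_2$. Thus
Lemma 5.1 applies, and we identify $G$ with $\Z_\Lambda$.

Divide $\{1,\ldots,(B-1)/2\}\subset\Z_B$ into consecutive intervals of length
$F$, called \emph{slots}. There are at least $F$ slots, which exceeds any
absolute constant needed below. We extend automorphisms of $G$ to
$\Z_B\times G$ by letting them fix $\Z_B$.

\subsection{Completing the exceptional matrix}

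\textbf{Lemma 6.2.} There is a set $\Sigma\subset\Z_B\times[\Lambda]$ with
\[
|\Sigma|\equiv54w\pmod{kw}
\]
such that $E(\Sigma)$ is a good graph on $\Z_B\times\Z_\Lambda$. It is the union
of a bounded, nonzero number of sets $I\times[\Lambda]$ and one set
$I\times[u]$, where the $I$ are distinct slots.

\textbf{Proof.} Take three copies of $W$. Number their $108$ copies of $G$ from
$1$ to $108$, using the same order within each copy of $W$. For each $t\in\Z_B$,
map the copy of $G$ numbered $v$ onto $\{t+2^{v+1}F\}\times G$. For an adjacent
pair $e=(v,v')$ with $v<v'$, put $\delta_e=2F(2^{v'}-2^v)$. These numbers are
distinct, so the union of the $B$ images is the good graph
\[
\bigcup_eE_{\theta_e}(\{\delta_e\}\times P_e),\qquad\text{where }\
\sum_e|P_e|=54w.
\tag{6.3}
\]
The intervals $D_e=(\delta_e-2F,\delta_e]$ are disjoint, and each consists of
two slots. We shall complete (6.3) to the union of the graphs
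$E_{\theta_e}(D_e\times G)=E(D_e\times G)$. The missing edges are given by boxes
of two kinds:
\[
D_e\times P'\quad\text{with $P'$ a box from Lemma 5.1(b)},\qquad\text{and}\qquad
(D_e\setminus\{\delta_e\})\times P_e.
\]

Split a box of the first kind into its two slots and pair the halves. Halve a
box of the second kind along the side in Lemma 5.1(a). Pair its first half with
the second half of the corresponding box in the next copy of $W$, taking the
three copies cyclically. In both cases a pair has the form $P,P+p$ with a common
automorphism $\theta$, and the first coordinate of $p$ is a bounded nonzero
multiple of $F$.

For each pair we choose a box $Q_0\subseteq G$ such that $kw$ divides
$|P|+F|Q_0|$. For a pair of the first kind, $F$ divides $|P|$. We take $Q_0$ to
be an interval of length less than $kw/F$, and put $z=(1,0)$.

For a pair of the second kind, $F^2$ divides $|P|$. Let $z$ be the direction in
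Lemma 5.1(a), let $o$ be its order, and put $m=\Lambda/o$. Since $m$ is coprime
to $o$, there is $b\in G$ that generates $G/\langle z\rangle$ and satisfies
$mb=Fz$. Take
\[
Q_0=[F]z+[u]b,\qquad 0\le u<kw/F^2.
\]
Every element of $G$ is uniquely $iz+jb$ with $i\in[o]$ and $j\in[m]$. Write
$u=u_1m+u_2$ with $u_2\in[m]$. Then $F(u_1+1)\le w/m+F\le o$. In these
coordinates $Q_0$ is given by $i<F(u_1+1)$ for $j<u_2$, and by $i<Fu_1$
otherwise. So $Q_0$ is a box, and its complement is a union of at most two boxes.

In either case, apply Lemma 4.3 with $Q$ a centered translate of $[F]\times Q_0$.
It gives a good graph consisting of $E_\theta(P)$, $E_\theta(P+p)$, and two
graphs $E(I'\times Q')$ and $E(I''\times Q'')$. Here $Q'$ and $Q''$ are
translates of $\theta Q_0$ and $Q_0$. The slot $I'$ is ours to choose, and $I''$
is its shift by the first coordinate of $p$. The number of pairs is bounded, so
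we can always take two unused slots.

Let $S$ be the union of all the sets $I'\times(G\setminus Q')$ and
$I''\times(G\setminus Q'')$, together with $I\times[u]$ for one more unused slot
$I$. Choose this last $u<kw/F$ so that $kw$ divides $|S|$. By Lemma 4.2(ii) with
$z=(1,0)$, the graph $E(S)$ is good. The union of all the graphs constructed is
$E(\Sigma)$ for a set $\Sigma$ of the stated shape. Every step after (6.3) added
a multiple of $kw$ to its size. $\square$

\subsection{Cutting three diagonals into nine}

\textbf{Lemma 6.3.} There are integer intervals $Y_i$ of length $\Lambda$ and
$U_i,V_i$ of length $\ell$, for $i=0,1,2$, with the following property. For
every $s\in[\Lambda]$, reduction modulo $N_0$ maps the pairs
\begin{align*}
(u,v)\in Y_i\times Y_i&\quad\text{with }v-u\equiv s\pmod\Lambda,\\
(u,v)\in U_i\times V_i&\quad\text{with }v-u\equiv s\pmod\ell,\\
(u,v)\in V_i\times U_i&\quad\text{with }v-u\equiv s-\Lambda\pmod\ell
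\end{align*}
bijectively onto the pairs in $\Z_{N_0}^2$ with $v-u\in\{s-\Lambda,\ s,\ s+\ell\}$.

\textbf{Proof.} Put $y_0=0$, $y_1=\Lambda$, $y_2=\Lambda+\ell$ and
$y_{i+3}=y_i+N_0$, so that $\Lambda\le y_{i+1}-y_i\le\ell$. Take
\[
Y_i=[y_i,y_i+\Lambda),\qquad U_i=[y_{i+1}-\ell,y_{i+1}),\qquad
V_i=[y_i+\Lambda,y_i+\Lambda+\ell).
\]
The pairs in question are exactly the following.
\[
\begin{array}{lll}
\toprule
\text{Square}&v-u&\text{Range of }u\\ \midrule
Y_i\times Y_i&s&[y_i,\ y_i+\Lambda-s)\\
U_i\times V_i&s&[y_i+\Lambda-s,\ y_{i+1})\\
Y_i\times Y_i&s-\Lambda&[y_i+\Lambda-s,\ y_i+\Lambda)\\
V_i\times U_i&s-\Lambda&[y_i+\Lambda,\ y_{i+1}+\Lambda-s)\\
U_i\times V_i&s+\ell&[y_{i+1}-\ell,\ y_i+\Lambda-s)\\
V_i\times U_i&s+\ell-N_0&[y_{i+1}+\Lambda-s,\ y_{i+3}-\ell)\\
\bottomrule
\end{array}
\]
As $i$ varies, the ranges in the first two lines partition $\Z_{N_0}$, and so do
those in the next two. The fifth line for $i$ and the sixth for $i-1$ join to
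give $[y_{i+1}-\ell,y_{i+2}-\ell)$, and these intervals also partition
$\Z_{N_0}$. $\square$

Identify the vertices of $K_N$ with $\Z_B\times\Z_{N_0}$, and put
\[
\Sigma^+=\Sigma+\{(0,-\Lambda),(0,0),(0,\ell)\}\subset\Z_B\times\Z_{N_0}.
\]
The three translates are disjoint. By Lemma 6.3, the edges of $E(\Sigma^+)$
split into the images of three copies of the good graph $E(\Sigma)$ and three
copies of
\[
\BC\bigl(\Z_B\times\Z_\ell,\ \Sigma\cup(c-\Sigma)\bigr),\qquad c=(0,\Lambda).
\tag{6.4}
\]
For the latter, the left side is $\Z_B\times U_i$ and the right side is
$\Z_B\times V_i$. The pairs in $V_i\times U_i$, read backwards, give the part
$c-\Sigma$.

To see that (6.4) is good, let $H$ be the subgroup of order $k$ in $\Z_\ell$.
Choose a slot $I$ with $I\times[\Lambda]\subseteq\Sigma$, and put
\[
S_0=I\times([m]+H),\qquad m=\frac{54w}{Fk}.
\]
By (6.2), $\ell-\Lambda+m\le55w\le\ell/k$. Hence $S_0\subseteq\Sigma$ and
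$|S_0|=54w$. Lemma 4.2(iii) applies to $S_0$. The size of $\Sigma\setminus S_0$
is divisible by $kw$, so Lemma 4.2(i) applies to this set with $z=(1,0)$. Thus
(6.4) is good, and therefore so is $E(\Sigma^+)$.

\subsection{The remaining edges}

We have $K_N=E(\Omega)$, where
\[
\Omega=\Bigl(\{0\}\times\bigl\{1,\ldots,\tfrac{N_0-1}2\bigr\}\Bigr)\cup
\Bigl(\bigl\{1,\ldots,\tfrac{B-1}2\bigr\}\times\Z_{N_0}\Bigr),
\qquad|\Omega|=\frac{Tw}2.
\]
Take a slot $I$ not used by $\Sigma$. Since $F^2$ divides both $(N_0-1)/2$ and
$kw$, there is a multiple $u<kw/F$ of $F$ such that
\[
S_1=\Bigl(\{0\}\times\bigl\{1,\ldots,\tfrac{N_0-1}2\bigr\}\Bigr)\cup(I\times[u])
\]
has size divisible by $kw$. Lemma 4.2(ii) with $z=(0,1)$ shows that $E(S_1)$ is
good.

The rest, $S_2=\Omega\setminus(\Sigma^+\cup S_1)$, is a bounded union of
products of a run of consecutive slots with an interval. By Lemma 6.2 and (6.1),
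\[
|S_2|\equiv\frac{Tw}2-3\cdot54w\equiv0\pmod{kw}.
\]
Lemma 4.2(ii) with $z=(1,0)$ shows that $E(S_2)$ is good. Hence
$K_N=E(\Sigma^+)\cup E(S_1)\cup E(S_2)$ is good. This proves Proposition 6.1.
$\square$

\section{Completion of the proof}

Every $w$ admissible in Proposition 6.1 gives, by Lemma 2.2, a Hadamard matrix
of order $T(Tw+1)$. This order is congruent to $4$ modulo $8$. We count these
weights by the method of Romanoff [15]. All implied constants below are
absolute.

Put $X=x/(16T^2F^2)$ and $M=2\prod_{p\le Z}p$. The number $M$ is small, and
$B\mid M$. Since $B\nmid12T$, we can choose $g_0\in\{1,2\}$ with
$B\nmid4Tg_0^2+1$. Then choose $a_1,a_2\equiv1\pmod{M/B}$, neither congruent to
$0$ or $-1$ modulo $B$, such that
\[
T(4F^2a_1a_2+4g_0^2)+1\equiv0\pmod B.
\]
Let $\mathcal G$ be the set of powers of two $g\equiv g_0\pmod B$ in
$[2F^2,X^{1/5}]$. Let $\mathcal N$ be the set of products $q_1q_2\le X$ of
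primes with
\[
X^{1/4}<q_1\le X^{1/3},\qquad q_2>X^{1/2},\qquad q_i\equiv a_i\pmod M,\qquad
\gcd(L_1,L_2)=1.
\]
For $n\in\mathcal N$ and $g\in\mathcal G$, the weight $w=4F^2n+4g^2$ is
admissible and $T(Tw+1)\le x$.

Without the coprimality condition, the Siegel--Walfisz theorem gives
$\asymp X/(\varphi(M)^2\log X)$ pairs $(q_1,q_2)$. A common prime factor $p$ of
$L_1$ and $L_2$ must exceed $Z$. For $p\le(\log X)^3$, the same theorem shows
that a proportion $O(p^{-2})$ of the pairs have this factor. For larger $p$,
counting integers in place of primes gives $O(Xp^{-2}\log X)$ pairs. Summing
over $p$, we lose a proportion $O(1/Z)+o(1)$. Therefore
\[
\frac X{M^2\log X}\ll|\mathcal N|\ll\frac X{\log X},\qquad
\frac{\log X}B\ll|\mathcal G|\ll\log X.
\]

Let $r(w)$ count the representations $w=4F^2n+4g^2$ with $n\in\mathcal N$ and
$g\in\mathcal G$. Then
\[
\sum_wr(w)\gg\frac X{M^2B}.
\tag{7.1}
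\]
Suppose that two representations of $w$ have $g'=2^tg$ with $t\ge1$. Then
$n-n'=(4^t-1)g^2/F^2$, and neither $n$ nor $n'$ has a prime factor up to
$X^{1/4}$. By the standard upper-bound sieve [10, Theorem 2.2], the number of
such pairs $(n,n')$ for given $g$ and $t$ is
\[
\ll\frac X{(\log X)^2}\prod_{p\mid4^t-1}\Bigl(1+\frac1p\Bigr).
\]
Romanoff [15] proved that
$\sum_{d\text{ odd}}\mu^2(d)/(d\operatorname{ord}_d2)$ converges. Expanding the
product, we deduce that its average over $t\le2\log X$ is bounded. Summing over
$g$ and $t$, and including the terms with $g=g'$, we obtain
\[
\sum_wr(w)^2\ll X.
\tag{7.2}
\]

By (7.1), (7.2) and the Cauchy--Schwarz inequality, the number of distinct
admissible weights is
\[
\gg\frac X{M^4B^2}=\frac x{16T^2F^2M^4B^2}.
\]
The last denominator is small, and distinct weights give distinct orders. This
proves Theorem 1.1. $\square$

\section*{References}

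\begin{enumerate}
\item Darcy Best and Hadi Kharaghani, ``Unbiased Complex Hadamard Matrices and
Bases,'' \emph{Cryptography and Communications} \textbf{2} (2010), 199--209;
arXiv:1209.4315.
\item Yu Qing Chen, ``On the Existence of Abelian Hadamard Difference Sets and a
New Family of Difference Sets,'' \emph{Finite Fields and Their Applications}
\textbf{3} (1997), 234--256.
\item Ching-Shui Cheng, ``An Application of the Kiefer--Wolfowitz Equivalence
Theorem to a Problem in Hadamard Transform Optics,'' \emph{The Annals of
Statistics} \textbf{15} (1987), 1593--1603.
\item R. Craigen, ``Signed Groups, Sequences, and the Asymptotic Existence of
Hadamard Matrices,'' \emph{Journal of Combinatorial Theory, Series A}
\textbf{71} (1995), 241--254.
\item Warwick de Launey and Daniel M. Gordon, ``On the Density of the Set of
Known Hadamard Orders,'' \emph{Cryptography and Communications} \textbf{2}
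(2010), 233--246; arXiv:1004.4872.
\item Sary Drappeau and Xuancheng Shao, ``Weyl Sums, Mean Value Estimates, and
Waring's Problem with Friable Numbers,'' \emph{Acta Arithmetica} \textbf{176}
(2016), 249--299.
\item Ronan Egan, Ilias Kotsireas, Stephen London, and P\'adraig \'O Cath\'ain,
``Recent Progress in the Construction of Hadamard Matrices,'' arXiv:2610.27175
(2026).
\item Elsa Frankel and John Urschel, ``On the Frobenius Norm of the Inverse of a
Non-Negative Matrix,'' \emph{Linear Algebra and its Applications} \textbf{708}
(2025), 193--203.
\item J. M. Goethals and J. J. Seidel, ``Orthogonal Matrices with Zero
Diagonal,'' \emph{Canadian Journal of Mathematics} \textbf{19} (1967),
1001--1010.
\item H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press,
London, 1974.
\item Hadi Kharaghani, ``New Class of Weighing Matrices,'' \emph{Ars
Combinatoria} \textbf{19} (1985), 69--72.
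\item Yinjie Li, ``An Independent Proof of the Even-Dimensional S-matrix
Inequality,'' arXiv:2608.29750 (2026).
\item Masahiko Miyamoto, ``A Construction of Hadamard Matrices,'' \emph{Journal
of Combinatorial Theory, Series A} \textbf{57} (1991), 86--108.
\item R. E. A. C. Paley, ``On Orthogonal Matrices,'' \emph{Journal of
Mathematics and Physics} \textbf{12} (1933), 311--320.
\item N. P. Romanoff, ``\"Uber einige S\"atze der additiven Zahlentheorie,''
\emph{Mathematische Annalen} \textbf{109} (1934), 668--678.
\item Jennifer Seberry Wallis, ``On the Existence of Hadamard Matrices,''
\emph{Journal of Combinatorial Theory, Series A} \textbf{21} (1976), 188--195.
\item N. J. A. Sloane and Martin Harwit, ``Masks for Hadamard Transform Optics,
and Weighing Designs,'' \emph{Applied Optics} \textbf{15} (1976), 107--114.
\item Vera T. S\'os, ``On the Distribution mod 1 of the Sequence $n\alpha$,''
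\emph{Annales Universitatis Scientiarum Budapestinensis, Sectio Mathematica}
\textbf{1} (1958), 127--134.
\item Richard J. Turyn, ``An Infinite Class of Williamson Matrices,''
\emph{Journal of Combinatorial Theory, Series A} \textbf{12} (1972), 319--321.
\item Richard J. Turyn, ``Hadamard Matrices, Baumert--Hall Units, Four-Symbol
Sequences, Pulse Compression, and Surface Wave Encodings,'' \emph{Journal of
Combinatorial Theory, Series A} \textbf{16} (1974), 313--333.
\item Ming-Yuan Xia, ``Some Infinite Classes of Special Williamson Matrices and
Difference Sets,'' \emph{Journal of Combinatorial Theory, Series A} \textbf{61}
(1992), 230--242.
\item Caden Young, ``An Asymptotic Form of the Hadamard Conjecture,''
arXiv:2612.12372 (2026).
\item Teng Zhang, ``The A-optimal Design Problem and the S-matrix Conjecture,''
arXiv:2609.20306 (2026).
\end{enumerate}

\end{document}
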